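\documentclass[reqno]{amsart}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{hyp}{Hypothesis}
\newtheorem{dfn}{Definition}
\newcommand{\bb}[1]{{\mathbb{#1}}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\adj}{\operatorname{adj}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Non-uniqueness in three dimensions]{Non-uniqueness in the inverse
resonance and inverse spectral problems in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
The resonances of a compactly supported perturbation of the Laplacian are
the poles of the meromorphic continuation of its resolvent. They are to an
open system what eigenvalues are to a closed one. The inverse resonance
problem asks whether eigenvalues and resonances together determine the
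operator.

For Schr\"odinger operators on a half line the answer is yes. This was
shown by Korotyaev \cite{Ko} for real potentials (see also Zworski
\cite{Zw}) and by Brown, Knowles, and Weikard \cite{BKW} for a class of
complex ones. Brown and Weikard \cite{BW} then treated perturbations of an
algebro-geometric background. They stress that resonances, which show up in
the scattering cross section, are accessible to experiment. Experiments,
however, take place in three dimensions, and the half line appears only
after spherical symmetry has been assumed.

Much less is known without that assumption. Resonances identify the ball
among obstacles in $\bb R^3$ (Hassell and Zworski \cite{HZ}) and, in the
semiclassical limit, certain radial potentials (Datchev and Hezari
\cite{DH}). In the opposite direction Christiansen \cite{C1}, \cite{C2}
found isoresonant potentials, but these are complex-valued. In the plane the
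two components $(-i\nabla+A)^2\pm\operatorname{curl}A$ of the Pauli operator
are intertwined by a first order operator, and Brooks and Perry \cite{BP}
used Sunada's covering method \cite{Su} to construct surfaces of positive
genus with the same resonances. Gordon and Perry \cite{GP} obtained
continuous families of isoresonant metrics on $\bb R^n$ for $n\geq8$.

The last result rests on the torus method of Gordon \cite{Go} and Schueth
\cite{S1}, \cite{S2}, which was developed for the corresponding problem on
closed manifolds. There it yields isospectral metrics on spheres down to
dimension five \cite{S2} and isospectral manifolds with different local
geometry down to dimension four \cite{S1}. To our knowledge it has remained
open whether there are non-isometric isospectral metrics on $S^3$ or $S^4$,
and whether isospectral closed three-manifolds must be locally isometric
(see Lin, Schmidt, and Sutton \cite{LSS} for the latter question). Nor do we
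know of an earlier nontrivial pair of isoresonant, selfadjoint, scalar,
compactly supported perturbations of the Laplacian on $\bb R^3$.

In this paper we show that uniqueness fails in three dimensions, for open as
well as for closed systems. We construct the following smooth and explicit
examples.
\begin{enumerate}
\item On $\bb R^n$, $n\geq2$: a compactly supported magnetic background and
two real, compactly supported, non-congruent electric potentials which give
the same eigenvalues, resonances, and scattering phases. All three fields
may be arbitrarily weak.
\item On $\bb R^n$, $n\geq3$: two acoustic media with the same resonances and
scattering phases which are not related by any change of variables.
\item On $S^3$: two isospectral Riemannian metrics which are not even
locally isometric.
\item For every $n\geq4$: two non-isometric isospectral metrics on $S^n$,
and two non-isometric isoresonant metrics on $\bb R^n$ which are Euclidean
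outside a compact set.
\end{enumerate}
We do not settle the case of $-\Delta+q$ with real $q$ and no background,
nor that of Laplace--Beltrami operators on $\bb R^2$, $\bb R^3$, or $S^2$.

All examples have one source. It is classical that a Hermitian Jacobi matrix
is unchanged, up to unitary equivalence, when the arguments of its
off-diagonal entries are altered. We look for equations which are
tridiagonal with respect to an angular momentum and for which such an
alteration produces another differential equation of the same kind. The
grading by angular momentum is borrowed from Christiansen, whose operators
are triangular and hence not selfadjoint. Defining an intertwining operator
one Fourier mode at a time is the idea of the torus method. That method,
though, needs operators which commute with the torus. Ours do not, and our
intertwining operator may also depend on the energy. These two freedoms make
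dimension three accessible.

Section \ref{prelim} collects the facts about resonances which we need.
Section \ref{mainproof} contains the general result, Theorem \ref{main}. In
Section \ref{schr} we apply it to Schr\"odinger operators and acoustic media
(Theorems \ref{tschr} and \ref{tac}). Section \ref{metrics} deals with
Riemannian metrics. Its principal results are Theorem \ref{tS3} on the
three-sphere and Theorem \ref{thigh} on higher dimensions.

\section{Preliminaries} \label{prelim}
Let $M$ be either a closed manifold or $\bb R^n$ with $n\geq2$. Fix a smooth
Riemannian metric $g_0$ on $M$, called the base metric, with volume element
$dV_0$. If $M=\bb R^n$ we require $g_0$ to be Euclidean outside a compact
set.

We call $(L,w)$ an \emph{admissible pair} if the following holds:
\begin{enumerate}
\item $L$ is a second order differential expression with smooth coefficients
and positive definite principal symbol, symmetric with respect to $dV_0$,
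and $w$ is a smooth positive function.
\item If $M=\bb R^n$, then $L=-\Delta$ and $w=1$ outside a compact set.
\end{enumerate}
The equation $Lu=\lambda wu$ is then the eigenvalue equation of the operator
$H=w^{-1}L$, which is selfadjoint in $L^2(M,w\,dV_0)$. The eigenfunctions of
$H$ are the smooth square integrable solutions. For instance, the operator
$H=-\Delta_g$ of a metric $g$ arises from $w=dV_g/dV_0$ and $L=-w\Delta_g$.

Now let $M=\bb R^n$. Denote by $\Sigma$ the punctured plane
$\bb C\setminus\{0\}$ if $n$ is odd and the Riemann surface of the logarithm
if $n$ is even. For $z\in\Sigma$ let $\bar z$ and $z^*$ be the points with
the same modulus as $z$ and with arguments $-\arg z$ and $\pi-\arg z$,
respectively. The operator $H$ is a black box perturbation of $-\Delta$ in
the sense of Sj\"ostrand and Zworski \cite{SZ}, and we use the following
three facts. For odd $n$ see Dyatlov and Zworski \cite[Chapter 4]{DZ}, and
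for even $n$ see Christiansen and Hislop \cite{CH}.
\begin{enumerate}
\item[(a)] The resolvent $(H-z^2)^{-1}:L^2_{\rm comp}\to L^2_{\rm loc}$
extends meromorphically from $0<\arg z<\pi$ to $\Sigma$. Let $m(z)$ be the
rank of $\oint(H-\zeta^2)^{-1}\zeta\,d\zeta$, taken over a small circle
about $z$. Then $m(z^*)=m(z)$. For $0\leq\arg z\leq\pi$ the number $m(z)$ is
the multiplicity of $z^2$ as an eigenvalue of $H$. The other poles are the
\emph{resonances}, and $m(z)$ is their multiplicity.

\item[(b)] For $z>0$ and $\phi\in C^\infty(S^{n-1})$ there is exactly one
solution of $Lu=z^2wu$ for which
\begin{equation} \label{asym}
u(\varrho\,\cdot)=\varrho^{(1-n)/2}\bigl(\e^{-iz\varrho}\phi
 +\e^{iz\varrho}\psi+o(1)\bigr)
\end{equation}
in $L^2(S^{n-1})$ as $\varrho\to\infty$, with some function $\psi$. The
scattering matrix is given by $S(z)\phi=i^{n-1}\psi(-\,\cdot)$. It is
unitary and $S(z)-I$ is of trace class. The arguments of its eigenvalues are
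the \emph{scattering phases}.

\item[(c)] The function $\det S$ extends meromorphically to $\Sigma$. The
order of its pole at $z$ equals $m(z)-m(\bar z)$, zeros being counted as
poles of negative order.
\end{enumerate}

We call two admissible pairs on a closed manifold \emph{isospectral} if they
have the same eigenvalues with the same multiplicities. We call two
admissible pairs on $\bb R^n$ \emph{isoresonant} if they have the same
eigenvalues and resonances with the same multiplicities and if, in addition,
their scattering matrices are unitarily equivalent for every
$z>0$.\footnote{In particular the total cross section averaged over incident
directions, which is a multiple of the squared Hilbert--Schmidt norm of
$S(z)-I$, is the same at every energy.}

\section{The main theorem} \label{mainproof}
Suppose that the torus $\bb T^k=(\bb R/2\pi\bb Z)^k$ acts smoothly on $M$ by
isometries of $g_0$, and by orthogonal linear maps if $M=\bb R^n$. For
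$\mu\in\bb Z^k$ let
$$\mathcal C_\mu=\{u\in C^\infty(M): u(\vartheta\cdot x)
 =\e^{i\mu\cdot\vartheta}u(x)\text{ for all }\vartheta\in\bb T^k,\ x\in M\},$$
and put $e=(1,0,\dots,0)\in\bb Z^k$.

\begin{dfn} \label{dp}
Two admissible pairs $(L_+,w_+)$ and $(L_-,w_-)$ are called \emph{partners}
if there is a function $f\in\mathcal C_e$ and if, for every real $\lambda$,
there are a differential expression $P$ and functions
$c_\pm:\bb Z^k\to\bb C$ satisfying the following conditions:
\begin{enumerate}
\item $P$ commutes with the action of $\bb T^k$.
\item For every $\mu\in\bb Z^k$ and every $u\in\mathcal C_\mu$
\begin{equation} \label{tri}
(L_\pm-\lambda w_\pm)u
 =Pu+c_\pm(\mu)fu+\overline{c_\pm(\mu-e)}\,\bar fu.
\end{equation}
\item $|c_+(\mu)|=|c_-(\mu)|$ for every $\mu\in\bb Z^k$.
\end{enumerate}
Both $P$ and $c_\pm$ may depend on $\lambda$.
\end{dfn}

\begin{thm} \label{main}
Partners on a closed manifold are isospectral. Partners on $\bb R^n$ are
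isoresonant.
\end{thm}

\begin{proof}
Fix a real number $\lambda$. By condition (3) there are numbers $\tau_\mu$
of modulus one such that
\begin{equation} \label{up}
\tau_{\mu+e}\,c_+(\mu)=\tau_\mu\,c_-(\mu)\qquad\text{for all }\mu\in\bb Z^k.
\end{equation}
Indeed, set $\tau_\mu=1$ when $\mu_1=0$ and proceed recursively in both
directions along each line $\mu+\bb Ze$, taking $\tau_{\mu+e}=\tau_\mu$
whenever $c_\pm(\mu)=0$. Replace $\mu$ by $\mu-e$ in \eqref{up}, take complex
conjugates, and multiply by $\tau_\mu\tau_{\mu-e}$. This gives
\begin{equation} \label{down}
\tau_{\mu-e}\,\overline{c_+(\mu-e)}=\tau_\mu\,\overline{c_-(\mu-e)}.
\end{equation}

Every smooth function is the sum of its Fourier components
$$u_\mu(x)=(2\pi)^{-k}\int_{\bb T^k}\e^{-i\mu\cdot\vartheta}
 u(\vartheta\cdot x)\,d\vartheta,\qquad u_\mu\in\mathcal C_\mu.$$
These components and all their derivatives decay faster than any power of
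$|\mu|$, locally uniformly on $M$. Hence
$$Uu=\sum_\mu\tau_\mu u_\mu$$
defines a continuous bijection of $C^\infty(M)$. Since the components are
mutually orthogonal with respect to every invariant measure, $U$ preserves
the norm of $L^2(M,dV_0)$.

For $u\in\mathcal C_\mu$ the three terms on the right of \eqref{tri} belong
to $\mathcal C_\mu$, $\mathcal C_{\mu+e}$, and $\mathcal C_{\mu-e}$,
respectively. Therefore \eqref{up} and \eqref{down} give
\begin{align*}
U(L_+-\lambda w_+)u
 &=\tau_\mu Pu+\tau_{\mu+e}c_+(\mu)fu
  +\tau_{\mu-e}\overline{c_+(\mu-e)}\,\bar fu\\
 &=(L_--\lambda w_-)Uu.
\end{align*}
By continuity this identity holds for all smooth $u$. Thus $U$ maps the
solutions of $L_+u=\lambda w_+u$ bijectively onto those of
$L_-u=\lambda w_-u$, and it preserves square integrability. So $\lambda$ has
the same multiplicity as an eigenvalue of $H_+$ and of $H_-$. All
eigenvalues being real, this proves the theorem for closed manifolds.

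Now let $M=\bb R^n$ and $\lambda=z^2$ with $z>0$. The torus acts on
$S^{n-1}$, and the same numbers $\tau_\mu$ define a unitary operator $U_0$ in
$L^2(S^{n-1})$. It commutes with the antipodal map and satisfies
$(Uu)(\varrho\,\cdot)=U_0(u(\varrho\,\cdot))$. If $u$ solves $L_+u=z^2w_+u$
and obeys \eqref{asym}, then $Uu$ solves the partner equation and obeys
\eqref{asym} with $U_0\phi$ and $U_0\psi$ in place of $\phi$ and $\psi$.
Hence
$$S_-(z)=U_0S_+(z)U_0^{-1}.$$
In particular $\det S_+=\det S_-$ on the positive axis, and therefore on all
of $\Sigma$.

Finally consider $d=m_+-m_-$. By (c) we have $d(\bar z)=d(z)$ and by (a) we
have $d(z^*)=d(z)$. Since the eigenvalues agree, $d$ vanishes for
$0\leq\arg z\leq\pi$. Finitely many applications of the two reflections move
any point of $\Sigma$ into that set, so $d$ vanishes identically.
\end{proof}

Remarks:
\begin{enumerate}
\item The proof covers the threshold $\lambda=0$ in the following sense. As
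$U$ preserves the $L^2$-norm on every sphere about the origin, it matches
the zero energy solutions with any prescribed rate of decay.
\item If $w_\pm=1$ and $c_\pm$ do not depend on $\lambda$, then $U$ is a
fixed unitary operator which commutes with radial cutoffs and intertwines
the resolvents. Fact (c) is then not needed. This is so in Theorem
\ref{tschr}(1) and in Theorem \ref{thigh}.
\end{enumerate}

\section{Schr\"odinger operators and acoustic media} \label{schr}
In this section $g_0$ is the Euclidean metric and $k=1$. We write
$x=(r\cos\theta,r\sin\theta,x')$ with $x'\in\bb R^{n-2}$, and $\bb T^1$ acts
by translating $\theta$. Let $X=(-x_2,x_1,0,\dots,0)$, so that $|X|=r$ and
$\nabla\cdot X=0$. The operator $D=-iX\cdot\nabla=-i\partial_\theta$ acts on
$\mathcal C_\mu$ as multiplication by $\mu$. We assume the following
hypothesis.

\begin{hyp} \label{H1}
$\Omega$ is the set of points at distance less than $1/2$ from the circle
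$\{r=1,\ x'=0\}$. The function $\chi\in C^\infty(\bb R^n)$ depends only on
that distance, is positive in $\Omega$, and vanishes elsewhere. Moreover,
$\eps>0$ and
$$f=\eps\chi\,\e^{i(r+\theta)},\qquad b=f+\bar f.$$
\end{hyp}

The factor $\e^{ir}$ turns the level sets of $b$ into spirals. Without it
the pairs below would be mirror images of each other.

\begin{thm} \label{tschr}
Let $n\geq2$ and assume Hypothesis \ref{H1}. Put
$$A=bX,\qquad p_\pm=2\Re\bigl((1\pm i)f\bigr),\qquad q_\pm=p_\pm-|A|^2.$$
These are real, smooth, and compactly supported, and they tend to zero with
all derivatives as $\eps\to0$. The following statements hold:
\begin{enumerate}
\item The operators $(-i\nabla+A)^2+q_+$ and $(-i\nabla+A)^2+q_-$ are
isoresonant. No Euclidean isometry carries $q_+$ into $q_-$.
\item If $\eps$ is so small that $w=1+b>0$, then $(-\Delta+p_+,w)$ and
$(-\Delta+p_-,w)$ are isoresonant. No Euclidean isometry which preserves $w$
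carries $p_+$ into $p_-$.
\end{enumerate}
\end{thm}

Gauge transformations and complex conjugation leave the electric potential
unchanged. So the operators in (1) are not related by any combination of
these with an isometry.

\begin{proof}
We have $(-i\nabla+A)^2=-\Delta+bD+Db+|A|^2$ and, for $u\in\mathcal C_\mu$,
$$(bD+Db)u=(2\mu+1)fu+(2\mu-1)\bar fu.$$
Hence the operators in (1) satisfy \eqref{tri} with $P=-\Delta-\lambda$ and
$c_\pm(\mu)=2\mu+2\pm i$. The pairs in (2) satisfy \eqref{tri} with the same
$P$ and $c_\pm(\mu)=1-\lambda\pm i$. In both cases $c_-=\overline{c_+}$, and
Theorem \ref{main} applies.

Write $f=a\e^{i\theta}$ with $a=\eps\chi\e^{ir}$. As a function of $\theta$
the potential $q_\pm$ is a trigonometric polynomial, in which $\e^{i\theta}$
and $\e^{2i\theta}$ have the coefficients $(1\pm i)a$ and $-r^2a^2$. In
particular its support is $\overline\Omega$. Suppose that
$q_-=q_+\circ\Phi$ for an isometry $\Phi$. Then $\Phi$ preserves
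$\overline\Omega$ and hence its central circle. It therefore preserves $r$
and $|x'|$ and replaces $\theta$ by $\theta+s$ or by $s-\theta$, where $s$ is
a constant.

In the first case a comparison of coefficients gives $1-i=(1+i)\e^{is}$ and
$\e^{2is}=1$, which are incompatible. In the second case it gives
$a=\bar a\,\e^{-is}$, so that $\e^{2ir}$ would be constant in $\Omega$. This
proves (1).

Likewise, an isometry which preserves $w$ preserves $\overline\Omega$. The
second case is impossible as before, and in the first we find $\e^{is}=1$.
Such an isometry leaves $p_+$ unchanged, and $p_+\neq p_-$.
\end{proof}

Next we consider the acoustic equation
$-\nabla\cdot\sigma\nabla u=\lambda wu$, where $\sigma$ is a real positive
definite matrix function. Two media $(\sigma,w)$ and
$(\tilde\sigma,\tilde w)$ are called \emph{equivalent} if there is a
diffeomorphism $\Phi$ of $\bb R^n$, with Jacobian matrix $J$, such that
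\begin{equation} \label{push}
\tilde\sigma\circ\Phi=\frac{J\sigma J^{\top}}{|\det J|},\qquad
\tilde w\circ\Phi=\frac{w}{|\det J|}.
\end{equation}
To tell media apart we will use the following identity. It holds for complex
functions $\gamma$ and $f$ and any real vector field $Y$, as one sees by
expanding the squares:
\begin{equation} \label{twist}
|Y(\gamma f)|^2-|Y(\bar\gamma f)|^2
 =4\Im(\bar\gamma\,Y\gamma)\,\Im(\bar f\,Yf).
\end{equation}

\begin{thm} \label{tac}
Let $n\geq3$, assume Hypothesis \ref{H1}, and put
$$\sigma=I+bXX^{\top},\qquad w_\pm=1+2\Re(\pm if).$$
For all sufficiently small $\eps$ the media $(\sigma,w_+)$ and
$(\sigma,w_-)$ are isoresonant but not equivalent.
\end{thm}

\begin{proof}
The pairs are admissible for small $\eps$. Since
$-\nabla\cdot\sigma\nabla=-\Delta+DbD$, equation \eqref{tri} holds with
$P=-\Delta-\lambda$ and $c_\pm(\mu)=\mu(\mu+1)\mp i\lambda$. So the media are
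isoresonant by Theorem \ref{main}.

Under \eqref{push} the function $F=\log\det\sigma-(n-2)\log w$ transforms as
a scalar, that is, $\tilde F\circ\Phi=F$. Hence equivalent media have the
same value of
$$E=\int_{\bb R^n}\sigma\nabla F\cdot\nabla F\,dx.$$
In our case $\det\sigma=1+r^2b$, so that
$$F_\pm=2\Re(\gamma_\pm f)+O(\eps^2),\qquad\gamma_\pm=r^2\mp i(n-2).$$
The error term is supported in $\overline\Omega$ and the estimate also holds
for its derivatives. Integration in $\theta$ removes the terms containing
$\e^{\pm2i\theta}$ and leaves
$E_\pm=2\int|\nabla(\gamma_\pm f)|^2dx+O(\eps^3)$. Now
$$\Im(\bar\gamma_+\nabla\gamma_+)=2(n-2)r\nabla r,\qquad
 \Im(\bar f\nabla f)=\eps^2\chi^2(\nabla r+\nabla\theta).$$
Thus \eqref{twist} gives
$$E_+-E_-=16(n-2)\eps^2\int_{\bb R^n}r\chi^2\,dx+O(\eps^3),$$
which is positive for small $\eps$.
\end{proof}

\section{Perturbations of base metrics} \label{metrics}
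\subsection{A family of metrics on the torus}
For a Laplace--Beltrami operator the coefficients $\sigma$ and $w$ cannot be
chosen independently, since $\det\sigma=w^{n-2}$. This relation is
nonlinear, and it normally creates higher harmonics which destroy
\eqref{tri}. We avoid them by perturbing with a complex symmetric matrix of
rank one.

From now on $k=2$. We work in an invariant open subset of $M$ of the form
$B\times\bb T^2$, on which the torus acts by translating the angles
$(\theta,\varphi)$. We write $\partial_1=\partial_\theta$ and
$\partial_2=\partial_\varphi$. For $b\in\bb R$ and $f,\beta\in\bb C$ define
the real symmetric matrix
$$h(b,f,\beta)=bI+2\Re\left(f
 \begin{pmatrix}1&\beta\\ \beta&\beta^2\end{pmatrix}\right).$$
We denote the adjugate of a matrix $h$ by $\adj h$, so that
$\adj h=(\det h)h^{-1}$ when $h$ is invertible.

\begin{lemma} \label{L1}
Let $h=h(b,f,\beta)$. Then the following statements hold:
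\begin{enumerate}
\item $\det h=b^2-4(\Im\beta)^2|f|^2+2b\Re\bigl((1+\beta^2)f\bigr)$.
\item If $\beta$ is constant, $b\in\mathcal C_0$, $f\in\mathcal C_e$, and
$u\in\mathcal C_\mu$, then
$$-\sum_{j,l=1}^2\partial_j\bigl((\adj h)_{jl}\,\partial_lu\bigr)
 =b|\mu|^2u+\kappa_\beta(\mu)fu+\overline{\kappa_\beta(\mu-e)}\,\bar fu,$$
where $\kappa_\beta(\mu)=(\beta\mu_1-\mu_2)(\beta\mu_1+\beta-\mu_2)$.
Moreover, $\kappa_{\bar\beta}=\overline{\kappa_\beta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\alpha=(1,\beta)^{\top}$ and
$K=f\alpha\alpha^{\top}+\bar f\bar\alpha\bar\alpha^{\top}$. Then
$\tr K=2\Re((1+\beta^2)f)$ and $\det K=|f|^2(\bar\beta-\beta)^2$. Statement
(1) follows from $\det(bI+K)=b^2+b\tr K+\det K$.

The adjugate is a linear function of a $2\times2$ matrix. Hence
$$\adj h=bI+fZZ^{\top}+\bar f\bar Z\bar Z^{\top},\qquad Z=(\beta,-1)^{\top}.$$
Since $fu\in\mathcal C_{\mu+e}$ and $\bar fu\in\mathcal C_{\mu-e}$, the last
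two terms contribute $(Z\cdot(\mu+e))(Z\cdot\mu)fu$ and
$(\bar Z\cdot(\mu-e))(\bar Z\cdot\mu)\bar fu$. This is statement (2).
\end{proof}

\subsection{The three-sphere}

\begin{lemma} \label{L2}
Let $M$ be a closed three-manifold. Suppose that $B$ is an open interval or
a circle, with coordinate $t$, and that $g_0=dt^2+d\theta^2+d\varphi^2$ on
$B\times\bb T^2$. Given $a\in C_c^\infty(B)$ put $f=\eps a(t)\e^{i\theta}$ and
$h_\pm=h(1,f,\e^{\pm i\pi/4})$. Regard $h_\pm$ as a quadratic form in
$(d\theta,d\varphi)$ and define
\begin{equation} \label{g3}
g_\pm=(\det h_\pm)\,dt^2+h_\pm
\end{equation}
on $B\times\bb T^2$ and $g_\pm=g_0$ elsewhere. For small $\eps$ these are
smooth Riemannian metrics and the following statements hold:
\begin{enumerate}
\item $g_+$ and $g_-$ are isospectral.
\item Uniformly on $B\times\bb T^2$ their scalar curvatures satisfy
$$R_\pm=2\eps\Re\bigl(v_\pm(t)\e^{i\theta}\bigr)+O(\eps^2),\qquad
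 v_\pm=(1\pm2i)a-(1\pm i)a''.$$
\end{enumerate}
\end{lemma}

\begin{proof}
On $B\times\bb T^2$ the volume density of $g_\pm$ is $w_\pm=\det h_\pm$. The
coefficient of $dt^2$ in \eqref{g3} was chosen so that
$$L_\pm=-w_\pm\Delta_{g_\pm}
 =-\partial_t^2-\sum_{j,l=1}^2\partial_j(\adj h_\pm)_{jl}\,\partial_l.$$
With $\beta_\pm=\e^{\pm i\pi/4}$ we have $\beta_\pm^2=\pm i$ and
$(\Im\beta_\pm)^2=1/2$, so Lemma \ref{L1}(1) gives
$$w_\pm=1-2|f|^2+2\Re\bigl((1\pm i)f\bigr).$$
Extend $f$ by zero. By Lemma \ref{L1}(2) equation \eqref{tri} holds on all
of $M$ with
$$P=-\Delta_{g_0}-\lambda(1-2|f|^2),\qquad
 c_\pm(\mu)=\kappa_{\beta_\pm}(\mu)-(1\pm i)\lambda.$$
For real $\lambda$ we have $c_-=\overline{c_+}$, and Theorem \ref{main}
proves (1).

If $G$ is a symmetric tensor in Cartesian coordinates, the scalar curvature
of $I+G$ equals $\operatorname{div}\operatorname{div}G-\Delta\tr G$ to first
order in $G$. The first order part of $g_\pm-g_0$ is twice the real part of
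the tensor whose nonzero entries are
$$G_{tt}=(1\pm i)f,\quad G_{\theta\theta}=f,\quad
 G_{\theta\varphi}=G_{\varphi\theta}=\beta_\pm f,\quad
 G_{\varphi\varphi}=\pm if.$$
Since $\partial_\theta^2f=-f$ and $\partial_\varphi f=0$ we find
$$\operatorname{div}\operatorname{div}G=(1\pm i)\partial_t^2f-f,\qquad
 \Delta\tr G=2(1\pm i)(\partial_t^2f-f).$$
The difference is $(1\pm2i)f-(1\pm i)\partial_t^2f$, which proves (2).
\end{proof}

\begin{thm} \label{tS3}
There are two smooth Riemannian metrics on $S^3$ whose Laplace--Beltrami
operators are isospectral and whose scalar curvatures have different minima.
In particular, the metrics are not locally isometric.

The same is true on the three-torus, where the metrics may be taken real
analytic and arbitrarily close to a flat one.
\end{thm}

\begin{proof}
First let $M=\bb T^3$, $B=\bb R/2\pi\bb Z$, and $a(t)=1+i+\cos t$. The
functions in Lemma \ref{L2}(2) are then
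$$v^0_+=(-1+3i)+(2+3i)\cos t,\qquad v^0_-=(3-i)+(2-3i)\cos t.$$
Hence
$$|v^0_+|^2=10+14\cos t+13\cos^2t,\qquad
 |v^0_-|^2=10+18\cos t+13\cos^2t.$$
Both maxima are attained at $t=0$, and they are $37$ and $41$. Therefore
$$\min R_+=-2\sqrt{37}\,\eps+O(\eps^2),\qquad
 \min R_-=-2\sqrt{41}\,\eps+O(\eps^2).$$
Together with Lemma \ref{L2}(1) this proves the claim for the torus.

For the sphere we use a base metric of nonnegative curvature which contains
a long flat piece. Choose a smooth concave function $\ell$ on $[0,\infty)$
with $\ell(s)=s$ near zero and $\ell(s)=1$ for $s\geq2$. For $N\geq1$ put
$$g_0=dt^2+\ell(N+2+t)^2d\theta^2+\ell(N+2-t)^2d\varphi^2,
 \qquad|t|\leq N+2.$$
The $\theta$-circles collapse smoothly at one end and the $\varphi$-circles
at the other. So this is a smooth metric on $S^3$, invariant under the
standard action of $\bb T^2$. Each of the halves $t\leq0$ and $t\geq0$ is
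the Riemannian product of a circle and a disc of Gauss curvature
$-\ell''/\ell\geq0$. Thus the scalar curvature of $g_0$ is nonnegative. On
$B=(-N,N)$ the metric has the form required in Lemma \ref{L2}.

Fix $\chi\in C_c^\infty(-1,1)$ with $0\leq\chi\leq1$ and $\chi(0)=1$, and let
$$a(t)=\chi(t/N)(1+i+\cos t).$$
Then $v_\pm(t)=\chi(t/N)v^0_\pm(t)+O(1/N)$ uniformly in $t$. We may therefore
fix $N$ so large that $0<\max|v_+|<\max|v_-|$. Outside $B\times\bb T^2$ both
scalar curvatures are nonnegative, and so
$$\min_{S^3}R_\pm=-2\eps\max|v_\pm|+O(\eps^2).$$
For small $\eps$ we get $\min R_-<\min R_+$. A point at which $R_-$ is
minimal then has no neighborhood isometric to an open subset of
$(S^3,g_+)$. The metrics are isospectral by Lemma \ref{L2}(1).
\end{proof}

\subsection{Higher dimensions}
The choice \eqref{g3} is particular to dimension three. In higher dimensions
we take $\beta=\pm i$, which allows us to keep the volume element fixed. A
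connection with nonzero curvature then prevents the two metrics from being
mirror images.

\begin{thm} \label{thigh}
Let $n\geq4$. Then the following statements hold:
\begin{enumerate}
\item There are two non-isometric smooth metrics on $\bb R^n$, Euclidean
outside a compact set, whose Laplace--Beltrami operators are isoresonant.
\item There are two non-isometric smooth metrics on $S^n$ whose
Laplace--Beltrami operators are isospectral.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\bb T^2$ act on $M=\bb R^n$ or $M=S^n\subset\bb R^{n+1}$ by rotating the
$(x_1,x_2)$-plane and the $(x_3,x_4)$-plane. A free orbit has an invariant
neighborhood of the form $\bb R^{n-2}\times\bb T^2$, with coordinates
$(y,\theta,\varphi)$. Let $B$ be the unit ball in $\bb R^{n-2}$ and define
$$\omega_1=d\theta+\tfrac12y_1^2\,dy_2,\qquad
 \omega_2=d\varphi+\tfrac12y_1^2\,dy_2.$$
Patching with the standard metric by means of an invariant cutoff function,
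we obtain an invariant base metric $g_0$ which equals
$dy^2+\omega_1^2+\omega_2^2$ on $B\times\bb T^2$.

Choose a real function $\chi\in C_c^\infty(B)$, not identically zero, and put
$$f=\chi(y)\,\e^{i(\theta+y_1^2)},\qquad b=\sqrt{1+4|f|^2},\qquad
 h_\pm=h(b,f,\pm i).$$
By Lemma \ref{L1}(1) we have $\det h_\pm=1$. As $\tr h_\pm=2b>0$, the
matrices $h_\pm$ are positive definite. Define
$$g_\pm=dy^2+\sum_{j,l=1}^2(h_\pm)_{jl}\,\omega_j\omega_l$$
on $B\times\bb T^2$ and $g_\pm=g_0$ elsewhere. These metrics have the volume
element $dV_0$.

Let $W=\partial_\theta+\partial_\varphi$. For all three metrics the vector
fields
$$Y_2=\partial_{y_2}-\tfrac12y_1^2W,\qquad Y_s=\partial_{y_s}\quad(s\neq2)$$
are orthonormal and orthogonal to the tori. They are also divergence free
and commute with $\partial_\theta$ and $\partial_\varphi$. Hence, on
$B\times\bb T^2$,
$$-\Delta_{g_\pm}=-\sum_{s=1}^{n-2}Y_s^2
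 -\sum_{j,l=1}^2\partial_j(\adj h_\pm)_{jl}\,\partial_l.$$
By Lemma \ref{L1}(2) equation \eqref{tri} holds on $M$ with
$$P=-\Delta_{g_0}-(b-1)(\partial_\theta^2+\partial_\varphi^2)-\lambda,
 \qquad c_\pm=\kappa_{\pm i}.$$
Theorem \ref{main} shows that the metrics are isoresonant or isospectral,
respectively.

It remains to distinguish them, and for this we compute their scalar
curvatures. The projection $B\times\bb T^2\to B$ is a Riemannian submersion
with flat base. Up to sign, the shape operator of a fiber in the direction
$Y_s$ is $T_s=\frac12h_\pm^{-1}Y_sh_\pm$. Its trace vanishes because
$\det h_\pm=1$. For a submersion with flat base and minimal fibers O'Neill's
formula (see Besse \cite[9.37]{Be}) reads
$$R_\pm=R_{\rm fiber}-\sum_s\tr T_s^2
 -\frac12\sum_{s<s'}\bigl|[Y_s,Y_{s'}]\bigr|^2.$$
We treat the three terms in turn.

On a fiber the metric $h_\pm$ depends only on $\theta$ and has determinant
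one. Locally it can thus be written as $d\theta^2/h_{22}+h_{22}\,d\tilde\varphi^2$,
where $h_{22}=b-2\Re f$. This gives
$R_{\rm fiber}=-\partial_\theta^2h_{22}=-2\Re f$.

Next, $\tr T_s^2=-2\det T_s=-\frac12\det(Y_sh_\pm)$. Since
$Y_sh_\pm=h(Y_sb,Y_sf,\pm i)$, Lemma \ref{L1}(1) gives
$\det(Y_sh_\pm)=(Y_sb)^2-4|Y_sf|^2$. This depends neither on the angles nor
on the sign.

Finally, the only nonzero bracket is $[Y_1,Y_2]=-y_1W$, and
$|W|^2=2b+2\Re(\pm2if)$. Altogether
$$R_\pm=R_0(y)-2\Re(\gamma_\pm f),\qquad\gamma_\pm=1\pm iy_1^2,$$
with a function $R_0$ which is the same for both signs.

Now $|dR_\pm|^2=\sum_s(Y_sR_\pm)^2+(b-2\Re f)(\partial_\theta R_\pm)^2$. The
mean value of this function over a fiber is
$$\sum_s(Y_sR_0)^2+2\sum_s|Y_s(\gamma_\pm f)|^2+2b\,|\gamma_\pm f|^2.$$
Only the middle term depends on the sign. We have $Y_s\gamma_+=0$ for
$s\neq1$, while $\Im(\bar\gamma_+Y_1\gamma_+)=2y_1$ and
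$\Im(\bar fY_1f)=2y_1\chi^2$. The two metrics agree outside
$B\times\bb T^2$, and so \eqref{twist} yields
$$\int_M|dR_+|^2\,dV_{g_+}-\int_M|dR_-|^2\,dV_{g_-}
 =128\pi^2\int_By_1^2\chi(y)^2\,dy>0.$$
Hence $g_+$ and $g_-$ are not isometric.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Be} A.~L. Besse.
\newblock {\em Einstein manifolds}.
\newblock Springer, Berlin, 1987.

\bibitem{BP} R.~Brooks and P.~A. Perry.
\newblock Isophasal scattering manifolds in two dimensions.
\newblock {\em Comm. Math. Phys.}, 223:465--474, 2001.

\bibitem{BKW} B.~M. Brown, I.~Knowles, and R.~Weikard.
\newblock On the inverse resonance problem.
\newblock {\em J. London Math. Soc. (2)}, 68:383--401, 2003.

\bibitem{BW} B.~M. Brown and R.~Weikard.
\newblock The inverse resonance problem for perturbations of
algebro-geometric potentials.
\newblock arXiv:math-ph/0306003, 2003.

\bibitem{C1} T.~Christiansen.
\newblock Schr\"odinger operators with complex-valued potentials and no
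resonances.
\newblock {\em Duke Math. J.}, 133:313--323, 2006.

\bibitem{C2} T.~Christiansen.
\newblock Isophasal, isopolar, and isospectral Schr\"odinger operators and
elementary complex analysis.
\newblock {\em Amer. J. Math.}, 130:49--58, 2008.

\bibitem{CH} T.~J. Christiansen and P.~D. Hislop.
\newblock Some remarks on resonances in even-dimensional Euclidean
scattering.
\newblock {\em Trans. Amer. Math. Soc.}, 368:1361--1385, 2016.

\bibitem{DH} K.~Datchev and H.~Hezari.
\newblock Resonant uniqueness of radial semiclassical Schr\"odinger
operators.
\newblock arXiv:1107.0960, 2011.

\bibitem{DZ} S.~Dyatlov and M.~Zworski.
\newblock {\em Mathematical theory of scattering resonances}.
\newblock Amer. Math. Soc., Providence, RI, 2019.

\bibitem{Go} C.~S. Gordon.
\newblock Isospectral deformations of metrics on spheres.
\newblock {\em Invent. Math.}, 145:317--331, 2001.

\bibitem{GP} C.~S. Gordon and P.~A. Perry.
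\newblock Continuous families of isophasal scattering manifolds.
\newblock {\em Math. Res. Lett.}, 13:631--651, 2006.

\bibitem{HZ} A.~Hassell and M.~Zworski.
\newblock Resonant rigidity of $S^2$.
\newblock {\em J. Funct. Anal.}, 169:604--609, 1999.

\bibitem{Ko} E.~Korotyaev.
\newblock Inverse resonance scattering on the half line.
\newblock {\em Asymptot. Anal.}, 37:215--226, 2004.

\bibitem{LSS} S.~Lin, B.~Schmidt, and C.~Sutton.
\newblock Geometric structures and the Laplace spectrum.
\newblock Preprint, 2019.

\bibitem{S1} D.~Schueth.
\newblock Isospectral manifolds with different local geometries.
\newblock {\em J. Reine Angew. Math.}, 534:41--94, 2001.

\bibitem{S2} D.~Schueth.
\newblock Isospectral metrics on five-dimensional spheres.
\newblock {\em J. Differential Geom.}, 58:87--111, 2001.

\bibitem{SZ} J.~Sj\"ostrand and M.~Zworski.
\newblock Complex scaling and the distribution of scattering poles.
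\newblock {\em J. Amer. Math. Soc.}, 4:729--769, 1991.

\bibitem{Su} T.~Sunada.
\newblock Riemannian coverings and isospectral manifolds.
\newblock {\em Ann. of Math. (2)}, 121:169--186, 1985.

\bibitem{Zw} M.~Zworski.
\newblock A remark on isopolar potentials.
\newblock {\em SIAM J. Math. Anal.}, 32:1324--1326, 2001.

\end{thebibliography}
\end{document}
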